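\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\let\eps=\varepsilon
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\dd{\,\mathrm d}
\def\wh{\widehat}
\def\wt{\widetilde}

\begin{document}
\title{Forcing smooth graphons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graphon is \emph{finitely forcible} if finitely many of its subgraph densities
determine all the others. Lov\'asz and Szegedy proved that no nonconstant polynomial
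is finitely forcible and asked whether there is any nonconstant continuous, or even
smooth, finitely forcible graphon.

We show that there are many. In fact, finitely forcible rational functions are dense
among the smooth graphons in every $C^k$-norm. Moreover, we determine which rational
functions of $\cos 2\pi(x-y)$ are finitely forcible: these are precisely the constants
and the functions that are not polynomials. The proofs replace the edges of a
four-cycle by gadgets in order to force pointwise equations, and then establish the
uniqueness of the solution by an energy argument.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The theory of quasirandom graphs, which goes back to Thomason~\cite{Th} and to Chung,
Graham, and Wilson~\cite{CGW}, shows that the densities of edges and of four-cycles
can determine all subgraph densities of a large graph. It is natural to ask which other
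structures can be described by finitely many densities. This question is best phrased
in the language of graph limits (see~\cite{Lov}).

A \emph{kernel} is a bounded symmetric measurable function $W\colon[0,1]^2\to\RR$, and
a \emph{graphon} is a kernel with values in $[0,1]$. The density of a finite simple
graph $F$ in $W$ is
\[
	t(F,W)=\int_{[0,1]^{V(F)}}\prod_{ij\in E(F)}W(x_i,x_j)\prod_{i\in V(F)}\mathrm dx_i\,.
\]
Two kernels are \emph{weakly isomorphic} if every graph has the same density in both.

\begin{dfn}\label{dfn:force}
A family of graphs $\cF$ \emph{forces} a graphon $W$ if every graphon $V$ with
$t(F,V)=t(F,W)$ for all $F\in\cF$ is weakly isomorphic to $W$. If some finite family
forces $W$, then $W$ is \emph{finitely forcible}.
\end{dfn}

In this situation every sequence of graphs with the correct limiting densities for
$F\in\cF$ converges to $W$. Finitely forcible graphons are therefore the unique
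asymptotic solutions of extremal problems with finitely many density constraints.

Lov\'asz and S\'os~\cite{LSos} proved that all step functions are finitely forcible
(see also~\cite{GKP}). The systematic study of the notion began with Lov\'asz and
Szegedy~\cite{LSz}, who forced several $\{0,1\}$-valued graphons that are not step
functions, among them threshold graphons (see also~\cite{DHJ}). Later constructions
showed that finitely forcible graphons can be very complicated~\cite{GKV,GKK}.
Cooper, Kr\'al', and Martins~\cite{CKM} proved that every graphon occurs inside a
finitely forcible one, and by a result of Kr\'al', L.~M.~Lov\'asz, Noel, and
Sosnovec~\cite{KLNS} it may even occupy almost all of it. For recent work on an
infinitesimal version of the notion we refer to Shu, Yu, and Zhang~\cite{SYZ}.

All of these nonconstant examples have jumps. The later ones are built on a partition
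of $[0,1]$ into parts that can be recognised by their degrees. Furthermore, the most
obvious continuous candidates fail, since Lov\'asz and Szegedy showed that a finitely
forcible graphon is a step function or has infinite rank, which excludes all
nonconstant polynomials. In the final section of~\cite{LSz} they asked whether some
nonconstant continuous, or even smooth, function on $[0,1]^2$ is finitely forcible.
To the best of our knowledge this question has remained open. We answer it in the
affirmative.

\begin{thm}\label{thm:example}
The nonconstant real analytic graphon
\[
	W(x,y)=\frac14\left(1+x+y+\frac{\partial^2}{\partial x\,\partial y}\,
	\frac{x(1-x)\,y(1-y)}{1+(x-y)^2}\right)
\]
is forced by the graphs with at most $32$ vertices.
\end{thm}

This graphon is not an isolated example. Although nonconstant polynomials are never
finitely forcible, arbitrarily small rational perturbations of them are.

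\begin{thm}\label{thm:dense}
Let $k\ge0$, let $f$ be a graphon of class $C^k$, and let $\eps>0$. There is a
nonconstant finitely forcible graphon $W$ with $\|W-f\|_{C^k}<\eps$ that is a rational
function without poles in $\RR^2$. The forcing family can be chosen to consist of
forests and of graphs whose only cycle has length four.
\end{thm}

In particular, every graphon is an $L^1$-limit of real analytic finitely forcible
graphons. In the proofs of these two theorems we identify a vertex by counting the
walks that start there. This is impossible in a regular graphon, and one may wonder
whether regular examples exist as well. Our next result settles this for a natural class
of graphons on the circle, in which all vertices look alike.

\begin{thm}\label{thm:circle}
Let $R$ be a real rational function mapping $[-1,1]$ into $[0,1]$. The graphon
\[
	W(x,y)=R\bigl(\cos2\pi(x-y)\bigr)
\]
is finitely forcible if and only if $R$ is constant or $R$ is not a polynomial.
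\end{thm}

The Poisson kernel provides regular examples that are as close to being quasirandom
as we wish.

\begin{cor}\label{cor:poisson}
For $0<r<1$ and $0<p\le\frac{1-r}{1+r}$ the $p$-regular graphon
\[
	W(x,y)=p\cdot\frac{1-r^2}{1+r^2-2r\cos2\pi(x-y)}
\]
is finitely forcible.\qed
\end{cor}

All our positive results remain valid if $V$ in Definition~\ref{dfn:force} is allowed
to be an arbitrary kernel, and we prove them in this form.

The approach is modelled on the work of Reiher and Schacht~\cite{RS} on forcing pairs
with triangles (see also~\cite{LL}). They observe that replacing each edge of a graph
$F$ by a triangle turns $t(F,W)$ into $t(F,U)$, where
\begin{equation}\label{eq:U}
	U(x,y)=W(x,y)\int_0^1W(x,z)W(y,z)\dd z\,.
\end{equation}
Applied to $K_2$ and $C_4$ this forces the pointwise equation $U\equiv p^3$, and an
extremal argument shows that $W\equiv p$ is its only solution. We keep the first step
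and allow other gadgets in place of the triangle. The task is then to find equations
that have a smooth nonconstant solution and leave little room for others. Our equations
will say that an unknown kernel $V$ is a prescribed rational function of a coordinate,
which is itself computed from $V$. The only remaining freedom is the distribution of
this coordinate. We remove it with one more constraint, which states that a strictly
convex energy attains its minimum.

Expressing pointwise conditions by densities and using degrees as coordinates are also
among the tools of~\cite{LSz}. The uniqueness of energy minimisers is a classical theme
of potential theory~\cite{La}.

\subsection*{Organisation}
Section~\ref{sec:gadgets} explains which equations can be forced.
Theorems~\ref{thm:example} and~\ref{thm:dense} are proved in Section~\ref{sec:energy},
and Theorem~\ref{thm:circle} is proved in Section~\ref{sec:circle}. Some open problems
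are collected in Section~\ref{sec:conc}.

\section{Pointwise equations}\label{sec:gadgets}

A \emph{gadget} is a simple graph $\Gamma$ with an ordered pair of distinct vertices,
called its \emph{roots}. For a kernel $V$ we let $\Gamma_V(x,y)$ be the integral
defining $t(\Gamma,V)$, except that the variables of the roots are fixed to be $x$
and $y$. An \emph{expression} $Z$ is a finite real linear combination of gadgets, and
$Z_V$ is defined by linearity. This is a bounded function, which need not be symmetric.
We call $Z$ \emph{open} if the roots are nonadjacent in each of its gadgets.

The constant $1$ is given by an open expression, and $V$ itself by an expression that
is not open. Gluing gadgets in series shows that for any expressions $X$ and $Y$ the
functions
\[
	(X_V\circ Y_V)(x,y)=\int X_V(x,z)Y_V(z,y)\dd z
	\qquad\text{and}\qquad
	\int X_V(x,z)Y_V(y,z)\dd z
\]
are given by open expressions. Gluing in parallel shows that $X_V\cdot Y_V$ is given by
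an expression if at least one of $X$ and $Y$ is open, and by an open expression if both
are. This restriction is needed to avoid multiple edges.

Given a kernel $W$, we say that a property of kernels \emph{can be imposed} if there is
a finite family $\cF$ such that every kernel $V$ with $t(F,V)=t(F,W)$ for all $F\in\cF$
has the property. Clearly, finitely many such properties can be imposed simultaneously.
Equations between functions are understood to hold almost everywhere.

\begin{lemma}\label{lem:impose}
Let $W$ be a kernel. Each of the following properties of $V$ can be imposed, provided
that $W$ has it.
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{it:int} $\iint Z_V=\kappa$, where $Z$ is an expression and $\kappa\in\RR$.
\item\label{it:zero} $Z_V=0$, where $Z$ is an expression.
\item\label{it:row} $\int X_V(x,y)^2\dd y=\kappa$, where $X$ is an open expression and
$\kappa\in\RR$.
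\item\label{it:many} A given polynomial in the quantities $X^{a}_V(x_i,x_j)$, where
$1\le i<j\le n$ and $X^1,\dots,X^m$ are open expressions, vanishes on $[0,1]^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{it:int} is clear. For~\ref{it:zero} we consider
\begin{equation}\label{eq:box}
	\int_{[0,1]^4}Z_V(x,y)Z_V(x',y)Z_V(x',y')Z_V(x,y')
	=\iint\Bigl(\int Z_V(x,y)Z_V(x',y)\dd y\Bigr)^2\dd x\dd x'\,.
\end{equation}
The left-hand side is a fixed linear combination of densities $t(F,V)$, where $F$
arises from $C_4$ by replacing each edge by a gadget of $Z$. These graphs are simple,
since different gadgets are attached to different pairs of vertices. If $T$ is the
integral operator belonging to $Z_V$, then the right-hand side vanishes if and only if
$TT^*=0$, i.e., if and only if $Z_V=0$.

In~\ref{it:row} and~\ref{it:many} we square the difference of the two sides and
integrate. As the expressions involved are open, the result is again a fixed linear
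combination of densities of simple graphs.
\end{proof}

\section{An energy condition}\label{sec:energy}

For an integer $m\ge1$ we set $b(x)=\bigl(x(1-x)\bigr)^m$ and define
\[
	L_m(x,y)=\frac{\partial^{2m}}{\partial x^m\,\partial y^m}\,
	\frac{b(x)\,b(y)}{1+(x-y)^2}
	\qquad\text{for }x,y\in\RR\,.
\]
This is a symmetric rational function whose denominator is a power of $1+(x-y)^2$.
The next lemma shows that $L_m$ ignores polynomials of small degree, but detects every
other deviation from the Lebesgue measure $\lambda$ on $[0,1]$.

\begin{lemma}\label{lem:energy}
Let $m\ge1$.
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{it:kill} Every polynomial $f$ of degree less than $m$ satisfies
$\int_0^1L_m(x,y)f(y)\dd y=0$ for all $x\in\RR$.
\item\label{it:unique} Let $\mu$ be a compactly supported probability measure on $\RR$
with $\int x^j\dd\mu=\int x^j\dd\lambda$ for all $j<m$. If
$\iint L_m\dd\mu\dd\mu=0$, then $\mu=\lambda$.
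\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{it:kill} we integrate by parts $m$ times. There are no boundary terms, because
$b$ has zeros of order $m$ at $0$ and $1$.

For~\ref{it:unique} we start from
$\frac1{1+z^2}=\frac12\int_\RR e^{i\xi z}e^{-|\xi|}\dd\xi$. Differentiating under the
integral sign we obtain
\begin{equation}\label{eq:Lm}
	L_m(x,y)=\frac12\int_\RR\psi_\xi(x)\,\overline{\psi_\xi(y)}\,e^{-|\xi|}\dd\xi\,,
	\quad\text{where}\quad
	\psi_\xi(x)=\frac{\mathrm d^m}{\mathrm dx^m}\bigl(b(x)e^{i\xi x}\bigr)\,.
\end{equation}
Hence the smooth function $h(\xi)=\int\psi_\xi\dd\mu$ satisfies
$\int|h(\xi)|^2e^{-|\xi|}\dd\xi=0$ and vanishes identically. Its derivatives at $\xi=0$
show that for every $k\ge0$ the polynomial
\[
	q_k(x)=\frac{\mathrm d^m}{\mathrm dx^m}\bigl(x^kb(x)\bigr)
\]
satisfies $\int q_k\dd\mu=0$. We also have $\int q_k\dd\lambda=0$, since the $(m-1)$-st
derivative of $x^kb(x)$ vanishes at $0$ and $1$. The degree of $q_k$ is exactly $m+k$,
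so $1,x,\dots,x^{m-1},q_0,q_1,\dots$ is a basis of the space of all polynomials. Thus
$\mu$ and $\lambda$ have the same moments. As both have compact support, they are equal.
\end{proof}

Let $T_V$ denote the integral operator of a kernel $V$, and let $\mathbf 1$ be the
constant function. Then $(T_V^j\mathbf 1)(x)$ is the density of paths of length $j$
starting at $x$. Both theorems will be deduced from the following criterion.

\begin{prop}\label{prop:criterion}
Let $Q(x,y)$ be a symmetric real polynomial, let $m\ge1$ and $\eta\ne0$, and let $W$ be
the restriction of $Q+\eta L_m$ to $[0,1]^2$. Suppose that there are
$c_0,\dots,c_n\in\RR$ with
\begin{equation}\label{eq:coordinate}
	x=\sum_{j=0}^nc_j\,(T_W^j\mathbf 1)(x)\qquad\text{for all }x\in[0,1]\,.
\end{equation}
Then there is a finite family $\cF$, consisting of forests and of graphs whose only
cycle has length four, such that every kernel $V$ with $t(F,V)=t(F,W)$ for all
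$F\in\cF$ is weakly isomorphic to $W$.
\end{prop}

\begin{proof}
We write $Q+\eta L_m=N/D$, where $D=(1+(x-y)^2)^{2m+1}$ and $N$ is a polynomial. For an
arbitrary kernel $V$ we define the bounded function
$u_V=\sum_{j=0}^nc_jT_V^j\mathbf 1$ and put
\begin{equation}\label{eq:Z}
	Z_V(x,y)=D\bigl(u_V(x),u_V(y)\bigr)\,V(x,y)-N\bigl(u_V(x),u_V(y)\bigr)\,.
\end{equation}
This is given by an expression. Each of its gadgets consists of two roots, which may be
adjacent, and of some paths hanging from them. By~\eqref{eq:coordinate} we have
$u_W(x)=x$ and, therefore, $Z_W=0$.

Let $J$ be the maximum of $m-1$ and the degree of $Q$ in either variable. By
Lemma~\ref{lem:impose} we can impose
\begin{equation}\label{eq:three}
	Z_V=0\,,\qquad
	\int_0^1u_V(x)^j\dd x=\int x^j\dd\lambda\quad\text{for }j\le J\,,\qquad
	t(K_2,V)=t(K_2,W)\,.
\end{equation}
The graphs needed for the first condition come from~\eqref{eq:box} and contain no cycle
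except possibly the original $C_4$. For the other conditions forests suffice.

Now let $V$ satisfy~\eqref{eq:three} and let $\mu$ be the distribution of $u_V(x)$ for
a uniformly chosen $x\in[0,1]$. Since $D$ has no real zeros, the first condition yields
\begin{equation}\label{eq:form}
	V(x,y)=(Q+\eta L_m)\bigl(u_V(x),u_V(y)\bigr)\,.
\end{equation}
The second condition implies $\iint Q\dd\mu\dd\mu=\iint Q\dd\lambda\dd\lambda$, and the
latter integral equals $t(K_2,W)$ by Lemma~\ref{lem:energy}\ref{it:kill}. Consequently
\[
	0=t(K_2,V)-t(K_2,W)=\eta\iint L_m\dd\mu\dd\mu\,,
\]
and Lemma~\ref{lem:energy}\ref{it:unique} gives $\mu=\lambda$. Together
with~\eqref{eq:form} this shows $t(F,V)=t(F,W)$ for every graph $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
We have $W=\frac14(1+x+y+L_1)$. For $x\in[0,1]$ and $b(x)=x(1-x)$ one computes
\[
	L_1(x,x)=b'(x)^2+2b(x)^2=1-4b(x)+2b(x)^2\le1\,.
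\]
By~\eqref{eq:Lm} and the Cauchy--Schwarz inequality it follows that $|L_1|\le1$ on
$[0,1]^2$, so $W$ is a graphon. Lemma~\ref{lem:energy}\ref{it:kill} gives
$(T_W\mathbf 1)(x)=(3+2x)/8$. Thus $W$ is nonconstant and~\eqref{eq:coordinate} holds
with $n=1$, so that Proposition~\ref{prop:criterion} applies.

In its proof $D$ has degree $6$ and $N$ has degree $7$. Hence each gadget
in~\eqref{eq:Z} has at most seven vertices besides its roots, and the graphs
in~\eqref{eq:box} have at most $4+4\cdot7=32$ vertices. As $J=1$, the remaining
conditions in~\eqref{eq:three} involve only $K_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Replacing $f$ by $\delta+(1-2\delta)f$ for a small $\delta>0$, and then by a Bernstein
polynomial, we may assume that $f$ is a symmetric polynomial that maps $[0,1]^2$ into
the open interval $(0,1)$. Choose $m\ge2$ larger than its degree, and let
$\cP\subseteq L^2[0,1]$ be the $m$-dimensional space of polynomials of degree less
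than $m$.

The map $Q\mapsto T_Q|_\cP$ is a linear bijection from the symmetric polynomials of
degree less than $m$ in each variable to the self-adjoint operators on $\cP$. The
determinant of the vectors
\begin{equation}\label{eq:krylov}
	\mathbf 1,\;T_Q\mathbf 1,\;\dots,\;T_Q^{m-1}\mathbf 1\in\cP
\end{equation}
is a polynomial in the coefficients of $Q$. It does not vanish identically. Indeed, it
is nonzero if, with respect to an orthonormal basis beginning with $\mathbf 1$, the
operator is tridiagonal with nonzero entries next to the diagonal. So there are
polynomials $Q$ arbitrarily close to $f$ for which~\eqref{eq:krylov} is a basis
of $\cP$.

Fix such a $Q$ sufficiently close to $f$ and then a sufficiently small $\eta>0$. Then
$W=Q+\eta L_m$ is a graphon with $\|W-f\|_{C^k}<\eps$. By
Lemma~\ref{lem:energy}\ref{it:kill} the operators $T_W$ and $T_Q$ agree on $\cP$. Since
$\cP$ contains the function $x$, condition~\eqref{eq:coordinate} holds. In particular,
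$W$ is nonconstant, and Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:circle}}\label{sec:circle}

On the circle no function of a single vertex can serve as a coordinate. Instead, we
shall write $\cos2\pi(x-y)$ as a quotient of two open expressions. The main difficulty
is to ensure that the denominator cannot vanish for the unknown kernel $V$.

\subsection{Notation}
Let $\cR$ be the ring of real rational functions without poles in $[-1,1]$, and let
$c\in\cR$ be the identity, $c(\zeta)=\zeta$. With $X\in\cR$ we associate the kernel
$\wt X(x,y)=X(\cos2\pi(x-y))$ and the real numbers $\wh X(k)=\wh X(-k)$ defined by
\[
	X(\cos\theta)=\sum_{k\in\ZZ}\wh X(k)e^{ik\theta}\,.
\]
So $X$ is a polynomial if and only if $\wh X$ has finite support. We write $X(\infty)$
for the value of $X$ at infinity, with $|X(\infty)|=\infty$ in the case of a pole. An
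\emph{exponential sequence} is a sequence $k\mapsto\sum_jp_j(k)\alpha_j^k$ with
finitely many (possibly no) complex polynomials $p_j$ and numbers $0<|\alpha_j|<1$.

\begin{fact}\label{fact:R}
A real even sequence is of the form $\wh X$ with $X\in\cR$ if and only if it agrees with
an exponential sequence for all large $k$. The agreement holds for all $k\ge0$ if and
only if $X(\infty)=0$. If $X$ is not a polynomial, then all integers are within bounded
distance of the support of $\wh X$.
\end{fact}

\begin{proof}
With $g(z)=\sum_{k\ge0}\wh X(k)z^k$ we have
$X\bigl(\frac{z+1/z}2\bigr)=g(z)+g(1/z)-g(0)$. By partial fractions, $X\in\cR$ is
equivalent to $g$ being rational without poles in the closed unit disc, and then
$X(\infty)=g(\infty)$. Expanding the partial fractions of $g$ into power series gives the
first two claims. For the last one, note that a nonzero exponential sequence satisfies a
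linear recurrence whose first and last coefficients are nonzero, so its runs of zeros
have bounded length.
\end{proof}

Thus for $X,Y\in\cR$ we can define $X\circ Y\in\cR$ by $\wh{X\circ Y}=\wh X\cdot\wh Y$.
The associated kernel is $\wt X\circ\wt Y$, and we have
\begin{equation}\label{eq:infty}
	X(\infty)=Y(\infty)=0\quad\Longrightarrow\quad(X\circ Y)(\infty)=0\,.
\end{equation}
Powers with respect to this product are denoted by $X^{\circ j}$. For $\sigma\ge1$ we put
\[
	\|X\|_\sigma=\sum_{k\in\ZZ}|\wh X(k)|\,\sigma^{|k|}\in[0,\infty]\,.
\]
This quantity is submultiplicative for both $X\cdot Y$ and $X\circ Y$. Every complex
number $\zeta$ equals $\frac{z+1/z}2$ for some $z$ with $1\le|z|\le2|\zeta|+1$, whence
\begin{equation}\label{eq:disc}
	|X(\zeta)|\le\|X\|_{2r+1}\qquad\text{whenever }|\zeta|\le r\,.
\end{equation}

\subsection{Recovering the cosine}\label{sec:cos}
In this subsection $R\in\cR$ is not a polynomial, the support of $\wh R$ generates the
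group $\ZZ$, and $W=\wt R$. Let $\cA$ be the set of all $X\in\cR$ such that
$\wt X=Z_W$ for some open expression $Z$. It contains the constants and $R^{\circ j}$
for all $j\ge2$, and it is closed under linear combinations and under both products.

We first approximate $c$ by elements of $\cA$. Isolating Fourier coefficients by playing
the two products against each other is a familiar idea from the theory of Schur rings
(see~\cite{Wi}, and~\cite{BBHMT} for the group $\ZZ$).

\begin{lemma}\label{lem:approx}
For all $\sigma\ge1$ and $\eps>0$ there is some $X\in\cA$ with $\|X-c\|_\sigma<\eps$.
\end{lemma}

\begin{proof}
Let $\cB$ be the set of all polynomials that can be approximated arbitrarily well by
elements of $\cA$ with respect to each $\|\cdot\|_\sigma$. It contains the constants and
is closed under linear combinations and both products. We regard its elements as even
trigonometric polynomials in $\theta$ and have to show $\cos\theta\in\cB$.

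For $X\in\cR$ and a real number $\tau\ne0$ we put
\[
	X_\tau=\sum_{k\colon\wh X(k)=\tau}e^{ik\theta}\,,
\]
which is a finite sum. If $f\in\cB$, then Lagrange interpolation expresses $f_\tau$ as a
linear combination of the powers $f^{\circ j}$ with $j\ge1$, so that $f_\tau\in\cB$.

We also have $R_\tau\in\cB$. To see this, consider the polynomial
\[
	g_N(z)=\Bigl(\frac z\tau\Bigr)^N\prod_{\tau'}\frac{z-\tau'}{\tau-\tau'}\,,
\]
where $\tau'$ runs through the finitely many values of $\wh R$ with $\tau'\ne\tau$ and
$|\tau'|\ge|\tau|$. For $N\ge2$ the element $X_N\in\cR$ with $\wh X_N(k)=g_N(\wh R(k))$
belongs to $\cA$. The coefficients of $X_N-R_\tau$ vanish if $|\wh R(k)|\ge|\tau|$, and
otherwise they are $O\bigl(|\wh R(k)/\tau|^N\bigr)$, uniformly in $k$ and $N$. Since
$\wh R$ decays exponentially, dominated convergence gives $\|X_N-R_\tau\|_\sigma\to0$ for
every $\sigma$.

Next we claim that
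\begin{equation}\label{eq:isolate}
	\text{if $f\in\cB$, $a\ge1$, and $\wh f(a)\ne0$, then $\cos a\theta\in\cB$.}
\end{equation}
By induction on the degree it suffices to treat the case that $a$ is the degree of $f$,
for afterwards we can subtract the leading term. Passing to $f_\tau$ with
$\tau=\wh f(a)$, we may assume that $\wh f$ is the indicator function of a set
$I\subseteq[-a,a]$ containing $a$ and $-a$. Let $N\ge2a$. The $k$-th Fourier coefficient
of the ordinary power $f^N$ is the number of sequences in $I^N$ with sum $k$. This number
is $1$ for $k=\pm Na$, and it differs from $1$ for all other $k$. Indeed, a nonconstant
sequence can be permuted. In a constant sequence with entries $j$, where $|j|<a$, we can
replace $2a$ entries by $a+j$ copies of $a$ and $a-j$ copies of $-a$ without changing the
sum. Hence $2\cos Na\theta=(f^N)_1\in\cB$ for all $N\ge2a$, and~\eqref{eq:isolate}
follows from
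\[
	\cos a\theta=2\cos(Na\theta)\cos\bigl((N+1)a\theta\bigr)
	-\cos\bigl((2N+1)a\theta\bigr)\,.
\]

Applying~\eqref{eq:isolate} to the polynomials $R_\tau$, we see that the set
$\{a\in\ZZ\colon\cos a\theta\in\cB\}$ contains the support of $\wh R$. Applying it to
the products $\cos a\theta\cdot\cos a'\theta$, we see that this set is a subgroup
of $\ZZ$. Therefore it contains $1$.
\end{proof}

The next lemma allows us to adjust the value of an approximation at infinity.

\begin{lemma}\label{lem:infty}
For every $\eps>0$ there is some $Y\in\cA$ with $\|Y\|_9<\eps$ and
$|(Y\circ Y)(\infty)|>4$.
\end{lemma}

\begin{proof}
Choose $j\ge2$ so large that $G=R^{\circ j}$ satisfies $\|G\|_9<\infty$, and let
$M=G\circ G$. If $M$ has a pole at infinity, then a small nonzero multiple of $G$ is as
required.

Otherwise let $P\in\cA$ be the positive multiple of $(M-M(\infty))^2$ with $\wh P(0)=1$,
which exists as $M$ is nonconstant. We have $\|P\|_9<\infty$ and $P(\infty)=0$. Moreover,
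$P(\cos\theta)$ is continuous and nonnegative, so $|\wh P(k)|<1$ for all $k\ne0$. Hence
$Y=3(P^{\circ N}-1)$ satisfies $\|Y\|_9<\eps$ for large $N$. By~\eqref{eq:infty} the
function $Y\circ Y=9(P^{\circ2N}-1)$ takes the value $-9$ at infinity.
\end{proof}

We can now turn the approximation into an exact formula.

\begin{prop}\label{prop:exact}
There are $X,Y,X'\in\cA$ and real polynomials $\chi$, $A$, $B$ in two variables such that
\[
	\Phi=2X\circ X+Y\circ Y\qquad\text{and}\qquad\Psi=2X'\circ X'
\]
have the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item\label{it:close} $\|\Phi-c\|_9<1/10$ and $\|\Psi-c\|_9<1/10$.
\item\label{it:curve} If $\zeta\in[-1,1]$ and $(s,t)=(\Phi(\zeta),\Psi(\zeta))$, then
$\chi(s,t)=0$ and $A(s,t)=\zeta B(s,t)$.
\item\label{it:inverse} If $(s,t)\in[-2,2]^2$ and $\chi(s,t)=0$, then $B(s,t)\ne0$, and
the number $\zeta=A(s,t)/B(s,t)$ satisfies $|\zeta|<4$ and $\Phi(\zeta)=s$.
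\end{enumerate}
\end{prop}

\begin{proof}
Since $2c\circ c=c$, Lemma~\ref{lem:approx} yields some $X\in\cA$ with
$\|2X\circ X-c\|_9<1/20$. If $|(2X\circ X)(\infty)|>2$ we take $Y=0$, and otherwise we
take $Y$ from Lemma~\ref{lem:infty} with $\eps=1/5$. In both cases
\[
	\|\Phi-c\|_9<1/10\qquad\text{and}\qquad|\Phi(\infty)|>2\,.
\]
Write $\Phi=N/D$ with coprime real polynomials, and let $d$ be the larger of their
degrees. Owing to $|\Phi(\infty)|>2$, the polynomial $N-sD$ has degree exactly $d$ for
every $s\in[-2,2]$. By compactness there is some $r\ge4$ such that for all these $s$ its
complex roots $\zeta_1,\dots,\zeta_d$, listed with multiplicities, have modulus at
most $r$.

By~\eqref{eq:disc} we have $|\Phi(\zeta)-\zeta|<1/10$ whenever $|\zeta|\le4$. Rouch\'e's
theorem, applied to $\Phi(\zeta)-s$ and $\zeta-s$, shows that exactly one of the roots
lies in the open disc of radius $4$. We label the roots so that
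\[
	|\zeta_1|<4\qquad\text{and}\qquad|\zeta_j|\ge4\quad\text{for }j\ge2\,.
\]
Using Lemma~\ref{lem:approx} again, we choose $X'\in\cA$ with
$\|\Psi-c\|_{2r+1}<1/10$. Then~\ref{it:close} holds, and~\eqref{eq:disc} gives
\begin{equation}\label{eq:far}
	|\Psi(\zeta_j)|\le r+1\quad\text{for all }j
	\qquad\text{and}\qquad
	|\Psi(\zeta_j)|>3\quad\text{for }j\ge2\,.
\end{equation}

Now consider the three polynomials in $t$
\[
	\prod_{j=1}^d\bigl(t-\Psi(\zeta_j)\bigr)\,,\qquad
	\sum_{i=1}^d\zeta_i\prod_{j\ne i}\bigl(t-\Psi(\zeta_j)\bigr)\,,\qquad
	\sum_{i=1}^d\prod_{j\ne i}\bigl(t-\Psi(\zeta_j)\bigr)\,.
\]
Their coefficients are symmetric rational functions of the roots and hence real rational
functions of $s$. By~\eqref{eq:far} they have no poles in $[-2,2]$, so they have a common
denominator $q(s)$ without zeros in this interval. Multiplying the three polynomials by
$q(s)$ we obtain $\chi$, $A$, and $B$, respectively.

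If $s\in[-2,2]$ and $t=\Psi(\zeta_1)$, then
\begin{equation}\label{eq:main-branch}
	\chi(s,t)=0\,,\qquad
	B(s,t)=q(s)\prod_{j\ge2}\bigl(t-\Psi(\zeta_j)\bigr)\,,\qquad
	A(s,t)=\zeta_1B(s,t)\,.
\end{equation}
In the situation of~\ref{it:curve} we have $|s|<2$ and $\zeta=\zeta_1$, so
\eqref{eq:main-branch} applies. In the situation of~\ref{it:inverse} the number $t$
equals some $\Psi(\zeta_j)$. Since $|t|\le2$, it follows from~\eqref{eq:far} that $j=1$
and that none of the factors of $B(s,t)$ in~\eqref{eq:main-branch} vanishes. This
proves~\ref{it:inverse}.
\end{proof}

\subsection{Forcing the circle}
We recognise the circle by a Gram determinant, as is customary in distance
geometry~\cite{Bl}. If $e_1,\dots,e_4$ are unit vectors in the plane and
$\gamma_{ij}=\langle e_i,e_j\rangle$, then
\begin{equation}\label{eq:gram}
	\det\begin{pmatrix}
		1&\gamma_{12}&\gamma_{14}\\
		\gamma_{12}&1&\gamma_{24}\\
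		\gamma_{13}&\gamma_{23}&\gamma_{34}
	\end{pmatrix}=0\,,
\end{equation}
because this is the matrix of inner products between $e_1,e_2,e_3$ and $e_1,e_2,e_4$.

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Constant graphons are forced by $K_2$ and $C_4$ (see~\cite{CGW}). For kernels this
follows from Lemma~\ref{lem:impose}\ref{it:zero} applied to $V-p$.

Suppose next that $R$ is a nonconstant polynomial and that a finite family $\cF$ is
given. Let $V$ be the step graphon with $N$ equal steps and values
$R(\cos(2\pi(i-j)/N))$. If $N$ is large, then $t(F,V)=t(F,W)$ for all $F\in\cF$, since
the average over $N$ equally spaced points integrates trigonometric polynomials of degree
less than $N$ exactly. However, $V\circ V$ takes only finitely many values, while the
distribution of the nonconstant trigonometric polynomial $W\circ W$ has no atoms. So some
moment of these two functions differs, which means that $t(K_{2,j},V)\ne t(K_{2,j},W)$
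for some $j$. Thus $W$ is not finitely forcible.

From now on we assume that $R$ is not a polynomial. If the support of $\wh R$ generates
$n\ZZ$, then by Fact~\ref{fact:R} we have $R(\cos\theta)=R^*(\cos n\theta)$ for some
$R^*\in\cR$ that is not a polynomial either. The graphons belonging to $R$ and $R^*$ are
weakly isomorphic. We may therefore suppose that $n=1$, so that the results of
Subsection~\ref{sec:cos} apply.

Let $X$, $Y$, $X'$, $\Phi$, $\Psi$, $\chi$, $A$, $B$ be given by
Proposition~\ref{prop:exact}. The Fourier coefficients of $\Phi$ are nonnegative, and
$\wh\Phi(\pm1)>0$ by~\ref{it:close}. Hence those of $(1+\Phi)^\ell$ are nonnegative, and
positive on $[-\ell,\ell]$. The coefficients of $R\circ R$ are nonnegative as well, and
by Fact~\ref{fact:R} all integers are within bounded distance of their support. For large
$\ell$ the function $H=(1+\Phi)^\ell\cdot(R\circ R)\in\cA$ therefore satisfies
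\begin{equation}\label{eq:Hpos}
	\wh H(k)>0\qquad\text{for all }k\in\ZZ\,.
\end{equation}

We fix open expressions representing $X$, $Y$, $X'$, $H$, and denote their values on a
kernel $V$ by $X_V$, $Y_V$, $X'_V$, $H_V$. For $x\in[0,1]$ we put
\[
	v_x=\bigl(\sqrt2\,X_V(x,\cdot),\,Y_V(x,\cdot)\bigr)\in L^2\oplus L^2
	\qquad\text{and}\qquad
	v'_x=\sqrt2\,X'_V(x,\cdot)\in L^2\,.
\]
The functions $\Phi_V(x,y)=\langle v_x,v_y\rangle$ and
$\Psi_V(x,y)=\langle v'_x,v'_y\rangle$ are given by open expressions, and for $V=W$ they
equal $\wt\Phi$ and $\wt\Psi$. Finally, we abbreviate
\[
	\gamma_V=\frac{A(\Phi_V,\Psi_V)}{B(\Phi_V,\Psi_V)}\,.
\]
By Proposition~\ref{prop:exact} we have $\gamma_W(x,y)=\cos2\pi(x-y)$. Hence $W$ has the
following properties, and Lemma~\ref{lem:impose} allows us to impose them on $V$.
\begin{enumerate}[label=\upshape(P\arabic*)]
\item\label{P1} $\|v_x\|^2=\Phi(1)$ and $\|v'_x\|^2=\Psi(1)$.
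\item\label{P2} $\chi(\Phi_V,\Psi_V)=0$.
\item\label{P3} The numbers $\gamma_{ij}=\gamma_V(x_i,x_j)$ satisfy~\eqref{eq:gram}.
\item\label{P4} $V=R(\gamma_V)$ and $H_V=H(\gamma_V)$.
\item\label{P5} $\iint\Phi_V^2=\iint\wt\Phi^2$ and $\iint H_V=\wh H(0)$.
\end{enumerate}
For~\ref{P1} we apply Lemma~\ref{lem:impose}\ref{it:row} to $X$, $Y$, and $X'$
separately. Properties~\ref{P3} and~\ref{P4} stand for the polynomial equations obtained
by multiplying with the reduced denominators of $R$ and $H$ and with powers of $B$. The
factor $V(x,y)$ occurs only linearly in~\ref{P4}, so
Lemma~\ref{lem:impose}\ref{it:zero} is applicable. It remains to show that every kernel
$V$ with these properties is weakly isomorphic to $W$.

Let $\nu$ be the distribution of $\omega_x=(v_x,v'_x)$ in the separable Hilbert space
$L^2\oplus L^2\oplus L^2$, and let $S$ be its support. We have $\nu(S)=1$, and a
continuous function on $S^n$ that vanishes $\nu^n$-almost everywhere vanishes
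identically. For $\omega=(v,v')$ and $\bar\omega=(\bar v,\bar v')$ in $S$ consider
\[
	(s,t)=\bigl(\langle v,\bar v\rangle,\langle v',\bar v'\rangle\bigr)\,.
\]
Since $\Phi(1),\Psi(1)<2$, property~\ref{P1} and the Cauchy--Schwarz inequality give
$(s,t)\in[-2,2]^2$, and~\ref{P2} gives $\chi(s,t)=0$. By
Proposition~\ref{prop:exact}\ref{it:inverse} the formula
\[
	\gamma(\omega,\bar\omega)=\frac{A(s,t)}{B(s,t)}
\]
thus defines a continuous symmetric function on $S^2$ with $|\gamma|<4$ and
$\Phi(\gamma)=s$. We have $\gamma_V(x,y)=\gamma(\omega_x,\omega_y)$ almost everywhere.
Moreover,~\ref{P1} and Proposition~\ref{prop:exact}\ref{it:curve} yield
$\gamma(\omega,\omega)=1$, and by~\ref{P3} equation~\eqref{eq:gram} holds for all
quadruples of points of $S$, whether they are distinct or not.

There are $\omega_1,\omega_2\in S$ with $|\gamma(\omega_1,\omega_2)|<1$. Otherwise
\ref{it:close} and~\eqref{eq:disc} would give $|\Phi_V|=|\Phi(\gamma_V)|>9/10$ almost
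everywhere, whereas~\ref{P5} and~\ref{it:close} imply
\[
	\iint\Phi_V^2=\iint\wt\Phi^2
	\le\Bigl(\frac1{\sqrt2}+\frac1{10}\Bigr)^2<\Bigl(\frac9{10}\Bigr)^2\,.
\]
So the matrix $\Lambda=\bigl(\gamma(\omega_i,\omega_j)\bigr)_{i,j\in\{1,2\}}$ is positive
definite, and we can define
\[
	e(\omega)=\Lambda^{-1/2}
	\begin{pmatrix}\gamma(\omega_1,\omega)\\ \gamma(\omega_2,\omega)\end{pmatrix}\in\RR^2
	\qquad\text{for }\omega\in S\,.
\]
For the quadruple $(\omega_1,\omega_2,\omega,\bar\omega)$ the determinant
in~\eqref{eq:gram} equals
$\det\Lambda\cdot\bigl(\gamma(\omega,\bar\omega)
-\langle e(\omega),e(\bar\omega)\rangle\bigr)$. Hence
$\gamma(\omega,\bar\omega)=\langle e(\omega),e(\bar\omega)\rangle$, and in particular
each $e(\omega)$ is a unit vector. Consequently there is a measurable map
$\vartheta\colon[0,1]\to\RR/\ZZ$ such that
\[
	\gamma_V(x,y)=\cos2\pi\bigl(\vartheta(x)-\vartheta(y)\bigr)
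\]
holds almost everywhere.

Now $\gamma_V$ takes values in $[-1,1]$, where the denominators of $R$ and $H$ do not
vanish. So the two equations in~\ref{P4} hold as written. Let $\mu$ be the distribution
of $\vartheta(x)$. By~\ref{P4} and~\ref{P5} we have
\[
	\wh H(0)=\iint H_V
	=\sum_{k\in\ZZ}\wh H(k)\,\Bigl|\int e^{2\pi ik\theta}\dd\mu(\theta)\Bigr|^2\,.
\]
The term with $k=0$ equals $\wh H(0)$, and~\eqref{eq:Hpos} implies that all other Fourier
coefficients of $\mu$ vanish. Thus $\mu$ is the uniform distribution. Since
$V(x,y)=R\bigl(\cos2\pi(\vartheta(x)-\vartheta(y))\bigr)$, we conclude that
$t(F,V)=t(F,W)$ for every graph $F$.
\end{proof}

\section{Concluding Remarks}\label{sec:conc}
Several questions suggest themselves.
\begin{itemize}
\item In view of Theorems~\ref{thm:dense} and~\ref{thm:circle} it is tempting to believe
that a nonconstant graphon given by a rational function is finitely forcible if and only
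if it has infinite rank. We cannot decide this even for $1/(1+x+y)$. Its degree function
involves a logarithm, so the argument of Section~\ref{sec:energy} does not apply.

\item For the Poisson kernel the connection with triangles is particularly close. If $W$
is the kernel from Corollary~\ref{cor:poisson} normalised by $p=1$, then the kernel $U$
from~\eqref{eq:U} satisfies
\[
	(1-r^3)\,U=(1+r)\bigl((1+r^2)\,W-r\,W\circ W\bigr)\,.
\]
For $r\to0$ both sides tend to $1$, which is the equation studied in~\cite{RS}. We do not
know whether this identity, regularity, and finitely many cycle densities already
determine~$W$.

\item Our arguments are qualitative. It would be interesting to know how close a graph
has to be to the graphon of Theorem~\ref{thm:example} if the relevant densities are
correct up to an error $\delta$. One may also ask for the least number of vertices needed
to force some nonconstant continuous graphon.

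\item The proof of Theorem~\ref{thm:circle} relies on the fact that rational functions on
the circle are closed under convolution. It leaves open the case of other natural
kernels, such as heat kernels or rotation invariant kernels on the two-dimensional
sphere.
\end{itemize}

\end{document}
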